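\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\tm}{\widetilde m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\He}{He}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
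\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Strong Convergence and Exact Norm Asymptotics for Graph Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Graph matrices are random matrices whose entries are polynomials of independent signs, formed according to a small graph called the shape. Matrix chaos inequalities determine their norms up to logarithmic factors, and the correct power of the logarithm was found recently. The leading constant, and the location of the spectrum of sums and products of graph matrices, have been known only for special shapes.

We prove that every finite family of graph matrices converges strongly once scalar factors are removed: the norm of any noncommutative polynomial in the normalized matrices converges to the norm of the same polynomial in explicit operators on a space of rooted graphs. This includes the shapes whose norms carry a logarithm, for which the limit involves an optimization of random energy type. In particular, we obtain the first-order asymptotics of the expected norm for every shape. As applications, we compute the norms of Z-shaped graph matrices and exhibit graph matrices with an outlier.
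\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The norm of an $n\times n$ Wigner matrix is $(2+o(1))\sqrt n$. \emph{Strong convergence} extends this fact to noncommutative polynomials: the norm of any polynomial in independent normalized Wigner matrices converges to the norm of the same polynomial in certain deterministic operators \cite{HT,And}. Such a theorem locates the entire spectrum, and turns questions about large random matrices into questions about one limiting object.

Many random matrices in average case complexity fall outside this theory. They are \emph{matrix chaoses}, meaning that their entries are general polynomials of independent variables. The central examples are the \emph{graph matrices} \cite{AMP}
\begin{equation}\label{eq:M}
 M_\alpha=\sum_{\varphi:V(\alpha)\hookrightarrow[n]}\Bigg(\prod_{e\in E(\alpha)}\omega_{\varphi(e)}\Bigg)\,e_{\varphi(U_\alpha)}e_{\varphi(V_\alpha)}^\top .
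\end{equation}
Here the shape $\alpha$ is a fixed graph with two tuples $U_\alpha,V_\alpha$ of vertices, and the $\omega_e$ are independent signs on the edges of the complete graph. These matrices span the matrix-valued functions of a random graph that respect relabeling, and they are the main tool behind sum-of-squares lower bounds such as \cite{BHK}. They encode tensor powers, entrywise products and row sums as well as ordinary products.

The matrix chaos inequalities of Bandeira, Lucca, Nizi\'c-Nikolac and van Handel \cite{BLNH} bound $\E\|M_\alpha\|$ by flattenings of its coefficients. They recover the estimates of \cite{AMP}, which are tight up to logarithms, and they remove the logarithms for some shapes. The exact order was the subject of \cite[Conjecture 31]{RS}. It was determined by Xu, Fu, Qiao and Tao \cite{XFQT}, who found explicit exponents such that
\begin{equation}\label{eq:order}
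 \E\|M_\alpha\|\asymp_\alpha n^{f(\alpha)}(\log n)^{g(\alpha)} .
\end{equation}
All these estimates lose a constant factor. They therefore cannot decide whether a combination of graph matrices of comparable size is positive semidefinite, which is the question behind a sharp threshold. Our goal is to remove this loss by proving strong convergence for graph matrices in general.

\medskip

\textbf{Contributions and prior work.}
Precise spectral information has been available for particular families. Cai and Potechin \cite{CP1,CP2} computed the limiting singular value distribution of Z-shaped graph matrices, which does not by itself control the norm. In their determination of the Lov\'asz theta function of $G(n,\frac12)$, Potechin and Xu \cite{PX} proved sharp norm bounds and a form of freeness for a class of shapes with one left and one right vertex. Exact edges are also known for some related models, including tensor products of GUE matrices \cite{CGH} and networks of independent Gaussian tensors \cite{XFQT}. We make two contributions.

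\medskip

\noindent(i) We attach an explicit operator to each shape and prove that any finite family of normalized graph matrices converges strongly to these operators (Theorem \ref{thm:main}). The matrices may share their randomness in any way. The only assumption is that every component of each shape meets $U_\alpha\cup V_\alpha$; the other components contribute scalar random factors.

\medskip

\noindent(ii) We deduce that the ratio of the two sides of \eqref{eq:order} converges for \emph{every} shape, and we identify the limit (Corollary \ref{cor:norm}). The proof does not use \eqref{eq:order}. In section \ref{sec:app} we evaluate the limit for several families. For example, the Z-shaped graph matrix has norm $(\frac{3\sqrt3}{2}+o(1))n$, while a clique on four or more vertices produces an eigenvalue outside the limiting bulk.

\medskip

We regard a random matrix as a multiplication operator on polynomials of low degree. This viewpoint was developed for Gaussian series by Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW}. Active components, and the fact that they govern the logarithm, are due to \cite{XFQT}. Gaussian limits and Hermite product rules for subgraph counts go back to Janson \cite{Jan}; see \cite{JP} for rooted diagrams. The constraints in our variational formula are those of the nonhierarchical random energy model of Bolthausen and Kistler \cite{BK}. The new ingredients are the limiting operators and a localization argument for the logarithmic case, where a first moment bound can give the wrong constant (Example \ref{ex:grem}).

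We work with fixed shapes and uniform signs, and do not treat sparse inputs. The limiting constant is expressed through norms of explicit operators; we do not claim that it always has a closed form.

\medskip

\textbf{Notation.}
Constants $C,c>0$ may depend on the shapes and polynomials under discussion, but not on $n$. We write $|x|$ for the Euclidean norm of a vector or the Hilbert--Schmidt norm of a matrix, and $\|M\|$ for the operator norm. A bound holds \emph{with very high probability} (w.v.h.p.) if, for every fixed $\nu$, it holds with probability $1-O(n^{-\nu})$ for constants that may depend on $\nu$.

\section{Strong convergence of graph matrices}

We fix the model in section \ref{sec:model} and construct the limiting operators in section \ref{sec:limit}. The results are stated in section \ref{sec:main}, and section \ref{sec:approach} describes the method. The proofs are given in Appendix \ref{sec:proofs}.

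\subsection{Graph matrices and separators}\label{sec:model}

It costs nothing to allow several random matrices or tensors as input. Fix finitely many \emph{relations}, each of which has an arity and is either ordered or unordered. An \emph{edge} on a set consists of a relation and an ordered or unordered tuple of distinct elements of that arity. A \emph{graph} is a vertex set with a finite set of edges. Two vertices are adjacent if they lie in a common edge, and the degree of a vertex is the number of edges containing it. We write $N(K)$ for the set of vertices outside $K$ that are adjacent to $K$. The $\omega_e$ are independent uniform signs indexed by the edges on $[n]$, and $\chi_\Gamma=\prod_{e\in\Gamma}\omega_e$.

One unordered relation of arity two gives the usual graph matrices. One ordered relation for each chaos coordinate gives the Rademacher chaoses of combinatorial type of \cite{BLNH}, with summation indices that are distinct and range over $[n]$.

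\begin{definition}[Shapes]
A \emph{shape} is a finite graph $\alpha$ with two tuples $U=U_\alpha$ and $V=V_\alpha$, each consisting of distinct vertices. Some vertices may be \emph{pins}, which are elements of $\N$; the others are \emph{free}. A \emph{realization} is an injection $\varphi:V(\alpha)\to[n]$ that fixes the pins. The graph matrix $M_\alpha$ is the sum \eqref{eq:M} over all realizations.
\end{definition}

Pins are an auxiliary device. A shape is \emph{reduced} if it has no pins and each of its components meets $U\cup V$. Except in Corollary \ref{cor:norm}, shapes have no isolated free vertices outside $U\cup V$. Interchanging $U$ and $V$ transposes $M_\alpha$. All isomorphisms below fix pins, and $\aut(\cdot)$ denotes the number of automorphisms.

\begin{definition}[Separators]
A \emph{separator} is a set of vertices that contains the pins and meets every path from $U$ to $V$. Its minimum size is $s(\alpha)$. For a minimum separator $S$, the components of $\alpha-S$ that avoid $U\cup V$ are called \emph{active}, and $\cA(S)$ is the set of these components. Let $a(\alpha)=\max_S|\cA(S)|$. A set $\cA=\cA(S)$ of size $a(\alpha)$ is a \emph{top family}, and $N(\cA)=\bigcup_{K\in\cA}N(K)$.
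\end{definition}

We use the normalizations
\[
 m_\alpha=n^{-(|V(\alpha)|-s(\alpha))/2}M_\alpha,\qquad \tm_\alpha=(\log n)^{-a(\alpha)/2}\,m_\alpha .
\]
Given finitely many shapes, fix an integer $k$ that bounds their numbers of vertices. Let $\cI$ be the set of tuples of at most $k$ distinct elements of $[n]$. We extend all graph matrices by zero to $\cI\times\cI$, so that they can be added and multiplied.

\begin{lemma}\label{lem:sep}
Let $S$ be a minimum separator of $\alpha$.
\begin{enumerate}[(a)]
\item Every free vertex of $S$ lies on a path from $U$ to $V$ that meets $S$ nowhere else.
\item If $\alpha$ is reduced, $\cA$ is a top family and $N(\cA)\subseteq S$, then $\cA(S)=\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from minimality. For (b), Menger's theorem provides $s(\alpha)$ disjoint paths from $U$ to $V$, and every minimum separator consists of one vertex from each. After a minimum separator is deleted, the remaining vertices of these paths are still joined to $U$ or to $V$. Thus each $K\in\cA$ avoids the paths, and hence avoids $S$. As $N(K)\subseteq S$, we get $K\in\cA(S)$. Finally, $|\cA|$ is maximal.
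\end{proof}

\subsection{The limiting operators}\label{sec:limit}

\begin{definition}[Configurations]
A \emph{configuration} $\gamma$ is a graph on $\N\sqcup F$ together with a tuple of at most $k$ distinct \emph{roots}. The elements of $\N$ are pins. The set $F$ of free vertices is finite, and each free vertex is a root or lies in an edge. We write $|\gamma|=|F|$. Isomorphisms must preserve the root tuple, and isomorphic configurations are identified. Let $\cF$ be the Hilbert space of functions on configurations with
\[
 \|\psi\|^2=\sum_\gamma\frac{|\psi(\gamma)|^2}{\aut(\gamma)} .
\]
\end{definition}

\subsubsection{Shapes without active components}

Suppose that $a(\beta)=0$, and let $S$ be a minimum separator. Let $A$ and $B$ be the unions of the components of $\beta-S$ that meet $U$ and $V$, respectively. An \emph{embedding} in $\gamma$ is an injection $\iota$ from $A\cup S$ to the vertices of $\gamma$ such that:
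\begin{itemize}
\item $\iota$ fixes the pins, maps $U$ to the root tuple, and maps $A$ to free vertices;
\item the edges of $\gamma$ that meet $\iota(A)$ are exactly the images of the edges of $\beta$ that meet $A$.
\end{itemize}
Extend $\iota$ by sending $B$ to new free vertices. Replace the edge set of $\gamma$ by its symmetric difference with $\iota(E(\beta))$, delete $\iota(A)$, and take $\iota(V)$ as the root tuple. By Lemma \ref{lem:sep}(a), the result $\gamma_\iota$ is a configuration. Define
\begin{equation}\label{eq:model}
 (\sT_S\psi)(\gamma)=\sum_\iota\psi(\gamma_\iota),\qquad \sm_\beta=\sum_{S}\sT_S ,
\end{equation}
where $S$ runs over the minimum separators. In words, one erases the part of the shape on one side of a separator and draws the part on the other side. We show in Lemma \ref{lem:intertwine} that $\sT_S$ is bounded, and that its adjoint is the corresponding operator of the transposed shape.

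\subsubsection{General shapes}

An active component whose neighbors receive prescribed labels acts as a scalar random variable. At exceptional labels this variable has order $\sqrt{\log n}$. We now describe which exceptional values can occur together.

\begin{definition}[Modes and fields]
A \emph{mode} $\mu$ is an isomorphism class of shapes with $U=V=\emptyset$ and no isolated vertices, in which the free vertices form a nonempty connected set and every edge contains a free vertex. Its set of pins is $\partial\mu$, and its number of free vertices is $|\mu|$. A \emph{field} is a finitely supported real family $z=(z_\mu)$. It is \emph{admissible} if
\begin{equation}\label{eq:adm}
 \sum_{\mu:\,\partial\mu\subseteq T}\frac{z_\mu^2}{\aut(\mu)}\le 2|T|\qquad\text{for every finite }T\subset\N .
\end{equation}
\end{definition}

Let $\alpha$ be reduced, let $\cA$ be a top family, and let $y:N(\cA)\to\N$ be injective. Turn each $x\in N(\cA)$ into the pin $y(x)$. Each $K\in\cA$, with the edges that meet it, then defines a mode $(K,y)$. Deleting these components and their edges leaves a shape $\beta(\cA,y)$. By Lemma \ref{lem:sep}(b), it has no active components. Define
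\begin{equation}\label{eq:modelz}
 \sm_\alpha(z)=\sum_{\cA}\sum_{y}\Bigg(\prod_{K\in\cA}z_{(K,y)}\Bigg)\sm_{\beta(\cA,y)} .
\end{equation}
The sum is finite. If $a(\alpha)=0$, it has one term and $\sm_\alpha(z)=\sm_\alpha$.

\subsection{The main theorems}\label{sec:main}

By a \emph{polynomial} $P$ in matrices or operators we mean a noncommutative polynomial in them and their adjoints, with coefficients in a fixed algebra $M_N(\CC)$.

\begin{theorem}[Strong convergence]\label{thm:main}
For all reduced shapes $\alpha_1,\dots,\alpha_r$ and every polynomial $P$,
\[
 \|P(\tm_{\alpha_1},\dots,\tm_{\alpha_r})\|\ \longrightarrow\ \sup_{z\ \mathrm{admissible}}\|P(\sm_{\alpha_1}(z),\dots,\sm_{\alpha_r}(z))\|<\infty
\]
as $n\to\infty$, in $L^p$ for every $p<\infty$.
\end{theorem}

If $P$ is self-adjoint, we may apply the theorem to $h\circ P$ for real polynomials $h$ and approximate continuous functions by polynomials. It follows that the spectrum of $P(\tm_{\alpha_1},\dots,\tm_{\alpha_r})$ converges in probability, in Hausdorff distance, to that of $\bigoplus_zP(\sm_{\alpha_1}(z),\dots,\sm_{\alpha_r}(z))$.

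Now let $\alpha$ be an arbitrary shape without pins. Let $\alpha_0$ be the union of its components that meet $U\cup V$. The rest of $\alpha$ consists of $h$ isolated vertices and of $j_\mu$ copies of each mode $\mu$ without pins. Let $\He_j$ be the monic Hermite polynomials, and let $g$ be a standard Gaussian variable.

\begin{corollary}[Exact norm asymptotics]\label{cor:norm}
For every shape $\alpha$ without pins,
\[
 \lim_{n\to\infty}\frac{\E\|M_\alpha\|}{n^{(|V(\alpha)|-s(\alpha)+h)/2}(\log n)^{a(\alpha_0)/2}}
 =\sup_{z\ \mathrm{admissible}}\|\sm_{\alpha_0}(z)\|\ \prod_\mu\aut(\mu)^{j_\mu/2}\,\E|\He_{j_\mu}(g)| ,
\]
and the limit is positive and finite.
\end{corollary}

Without active components, the upper bound comes with a polynomial rate.

\begin{theorem}[Shapes without active components]\label{thm:rate}
Let $\beta_1,\dots,\beta_r$ be shapes, possibly with pins, such that $a(\beta_i)=0$. Let $X=P(m_{\beta_1},\dots,m_{\beta_r})$ and $\sX=P(\sm_{\beta_1},\dots,\sm_{\beta_r})$. Then, for all large $n$,
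\[
 \PP\big[\|X\|>\|\sX\|+n^{-c}\big]\le e^{-n^c}.
\]
If $P$ has scalar coefficients and $u=(1,\dots,j)$, then $\E X[u,u]\to\langle\delta_u,\sX\delta_u\rangle$, where $\delta_u$ is the indicator of the edgeless configuration rooted at the pins $u$.
\end{theorem}

For shapes without pins, the last statement gives the limits of expected normalized traces. These see only the part of $\cF$ generated by $\delta_u$, and the norm can be attained elsewhere.

\subsection{Localization approach}\label{sec:approach}

Let $M_\alpha$ act on random vectors. In the basis $e_u\chi_\Gamma$ it edits the rooted graph $(u,\Gamma)$, and the vertices of $\alpha$ that are present both before and after an edit form a separator. Only minimum separators matter. On vectors that are symmetric in all but finitely many labels, the edits are those of \eqref{eq:model}. This yields Theorem \ref{thm:rate}.

With active components, the norm comes from a few exceptional labels, and it is essential to count only those that occur in a typical sample. For the upper bound we use the square root of the Gibbs state $e^{tX}/\Tr e^{tX}$ as a test vector. It has unit norm for every value of the signs, so it gives no extra weight to rare samples. Its mean Fourier degree is nevertheless only $O(\log n)$. We then split its Fourier expansion according to the restriction of $\Gamma$ to a sparse random set of edges. This reveals a bounded set $Q$ containing the labels of high degree, and it preserves the pointwise normalization. On each piece, $X$ is close to a polynomial in shapes with pins in $Q$ and no active components, to which Theorem \ref{thm:rate} applies. For the lower bound, a second moment argument finds labels that approximately realize any admissible field.

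\section{Applications}\label{sec:app}

In this section edges are unordered pairs, and limits are in probability.

\subsection{Z-shaped graph matrices}

The Z-shape with $r$ layers is the path $u_1v_1u_2v_2\cdots u_rv_r$, with $U=(u_1,\dots,u_r)$ and $V=(v_1,\dots,v_r)$. The case $r=1$ is a Wigner matrix, and $r=2$ is the Z-shaped matrix of \cite{CP1}.

\begin{theorem}
For the Z-shape with $r$ layers, $n^{-r/2}\|M_\alpha\|\to\lambda\coloneqq\sqrt{(r+1)^{r+1}/r^r}$.
\end{theorem}

\begin{proof}
Here $a(\alpha)=0$, so we must show that $\|\sm_\alpha\|=\lambda$. Cai and Potechin \cite{CP1,CP2} proved that $n^{-r}\E\Tr(m_\alpha m_\alpha^\top)^p\to\frac1{rp+1}\binom{(r+1)p}{p}$ for each $p$. By Theorem \ref{thm:rate}, this number is at most $\|\sm_\alpha\|^{2p}$. Letting $p\to\infty$ gives $\|\sm_\alpha\|\ge\lambda$.

The minimum separators are $S_j=\{v_1,\dots,v_j,u_{j+1},\dots,u_r\}$ for $0\le j\le r$. An embedding for $S_j$ is unique if it exists, since the images of $v_1,v_2,\dots$ are forced in turn. The same holds for the transposed shape. In the orthonormal basis of $\cF$, therefore, $\sm_\alpha$ is the biadjacency operator of a bipartite multigraph on configurations. Give a link arising from $S_j$ the index $j$ at its row end and the index $r-j$ at its column end. Embeddings can be restricted, so the indices at any node are $0,1,\dots,d$ for some $d\le r$. Call the link with index $d$ the last link of that node.

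Every link is last for at least one of its ends. This is clear for $j\in\{0,r\}$. For $0<j<r$, if the link is not last at a given end, then that configuration contains the edge between the images of $v_j$ and $u_{j+1}$. But $\sT_{S_j}$ toggles this edge, so only one of the two configurations contains it.

Let $x_i=\lambda(\frac r{r+1})^i$. Then $1/x_{r-i}=x_i-x_{i+1}$ and $x_ix_{r-i}=r+1$. At each node, give the link with index $i$ the weight $x_i$ if it is last, and $1/x_{r-i}$ otherwise. The weights at each node sum to $\lambda$, and the two weights $w,w'$ of each link satisfy $ww'\ge1$. Summing $2|fg|\le w|f|^2+w'|g|^2$ over the links gives $\|\sm_\alpha\|\le\lambda$.
\end{proof}

\subsection{Graph matrices with an outlier}

\begin{proposition}
Let $\alpha$ be the complete graph on $r\ge3$ vertices, with $U=(u)$, $V=(v)$ and $u\ne v$. The mean spectral distribution of the $n\times n$ matrix $m_\alpha$ converges to the semicircle law of radius $2\sqrt{(r-2)!}$, while
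\[
 \|m_\alpha\|\to(r-1)\sqrt{(r-3)!}\,.
\]
In particular, there is an outlier for every $r\ge4$.
\end{proposition}

\begin{proof}
The minimum separators are $\{u\}$ and $\{v\}$, and $\sm_\alpha=\sT+\sT^*$ with $\sT=\sT_{\{v\}}$. We have $(\sT^*\psi)(\gamma)=\psi(\gamma^+)$, where $\gamma^+$ is obtained by attaching a clique at the root and moving the root to one of its new vertices. Every embedding for $\{v\}$ in $\gamma^+$ leads back to $\gamma$. There are $(r-1)!$ such embeddings if the root of $\gamma$ is free and isolated, and $(r-2)!$ otherwise. Hence $\sT/\sqrt{(r-2)!}$ is a direct sum of unilateral shifts with weights $(1,1,\dots)$ or $(\sqrt{r-1},1,1,\dots)$.

The vector $\delta_{(1)}$ starts a chain of the first kind, which gives the semicircle law. The Jacobi matrix of the second kind has essential spectrum $[-2,2]$. It has an eigenvalue $\rho+1/\rho$ with $|\rho|<1$ exactly when $\rho+1/\rho=(r-1)\rho$. Its norm is thus $(r-1)/\sqrt{r-2}$.
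\end{proof}

The same ratio of outlier to bulk edge occurs for adjacency matrices of Gaussian hypergraphs \cite{MPT}, where the hyperedge weights are independent.

\subsection{Shapes with a logarithmic factor}

Paths with leaves are used in \cite{XFQT} to illustrate the exponent in \eqref{eq:order}. We can now supply the constant.

\begin{proposition}
Let $\alpha$ be a path from $U=(u)$ to $V=(v)$ with $q_i$ leaves attached to its $i$th inner vertex, and suppose that $a=\max_iq_i\ge1$. Then $a(\alpha)=a$ and
\[
 \|\tm_\alpha\|\to\Big(\frac{2^a}{a!}\prod_iq_i!\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
A top family consists of the leaves at an inner vertex $j$ with $q_j=a$. Its coefficient in \eqref{eq:modelz} is $z_y^a$, where $z_y$ is the field of a leaf at the pin $y$. The largest admissible value of $|z_y|$ is $\sqrt2$. The only minimum separator of $\beta(\cA,y)$ is $\{y\}$. A configuration that admits an embedding determines $j$ and $y$, and determines the embedding up to permutations of leaves. The same holds for the transposed shape. So the terms of \eqref{eq:modelz} have orthogonal ranges, as do their adjoints, and $\|\sm_{\beta(\cA,y)}\|^2=\prod_{i<j}q_i!\prod_{i>j}q_i!$.
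\end{proof}

\begin{example}[Diagonal shapes]\label{ex:grem}
If $\alpha$ is reduced and $U=V$, then $U$ is the only minimum separator, and the limit of $\|\tm_\alpha\|$ is the maximum of $\prod_K|z_{(K,y)}|$ subject to \eqref{eq:adm}. Take $U=V=(x,x')$, with two leaves at $x$ and one common neighbor of $x$ and $x'$. The limit is
\[
 \max\{z_1^2|z_2|:\ z_1^2\le2,\ z_1^2+z_2^2\le4\}=2\sqrt2 .
\]
A first moment bound over the diagonal entries sees only the second constraint, which gives the larger value $16/(3\sqrt3)$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AMP} K. Ahn, D. Medarametla, and A. Potechin. Graph matrices: norm bounds and applications. arXiv:1604.03423.

\bibitem{And} G. W. Anderson. Convergence of the largest singular value of a polynomial in independent Wigner matrices. \emph{Ann. Probab.} 41, 2013.

\bibitem{RS} A. S. Bandeira, D. Dmitriev, K. Lucca, P. Nizi\'c-Nikolac, and A. R\"odder. Randomstrasse101: Open problems of 2025. arXiv:2603.29571.

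\bibitem{BKNPW} A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti, and R. Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.

\bibitem{BLNH} A. S. Bandeira, K. Lucca, P. Nizi\'c-Nikolac, and R. van Handel. Matrix chaos inequalities and chaos of combinatorial type. arXiv:2412.18468.

\bibitem{BHK} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, and A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.} 48, 2019.

\bibitem{BK} E. Bolthausen and N. Kistler. On a nonhierarchical version of the generalized random energy model. \emph{Ann. Appl. Probab.} 16, 2006.

\bibitem{CP1} W. Cai and A. Potechin. The spectrum of the singular values of Z-shaped graph matrices. arXiv:2006.14144.

\bibitem{CP2} W. Cai and A. Potechin. On mixing distributions via random orthogonal matrices and the spectrum of the singular values of multi-Z shaped graph matrices. arXiv:2206.02224.

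\bibitem{CGH} C.-F. Chen, J. Garza-Vargas, and R. van Handel. A new approach to strong convergence II. The classical ensembles. \emph{Geom. Funct. Anal.}, 2026.

\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162, 2005.

\bibitem{Jan} S. Janson. Orthogonal decompositions and functional limit theorems for random graph statistics. \emph{Mem. Amer. Math. Soc.} 111, 1994.

\bibitem{JP} C. Jones and L. Pesenti. Fourier analysis of iterative algorithms. Preprint, 2024.

\bibitem{MPT} S. S. Mukherjee, D. Pal, and H. Talukdar. Spectra of adjacency and Laplacian matrices of Erd\H os--R\'enyi hypergraphs. Preprint, 2024.

\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PX} A. Potechin and J. Xu. Sharp Lov\'asz-theta bounds on random graphs. arXiv:2609.30064.

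\bibitem{XFQT} H. Xu, S. Fu, Y. Qiao, and D. Tao. Sharp norms from finite structure: graph matrices and structured chaoses. arXiv:2609.14266.

\end{thebibliography}

\appendix

\section{Proofs of the main theorems}\label{sec:proofs}

Throughout, $1\le\ell\le n^c$ for a sufficiently small $c$, and $Q\subset[n]$ is a set of bounded size that contains the pins of the shapes under discussion. Constants may depend on $|Q|$ unless we say otherwise.

\subsection{Decomposition into cuts}

Let $\cH$ be the space of random vectors $\phi(\omega)\in\CC^{\cI}$, with $\|\phi\|^2=\E|\phi|^2$. It has the orthonormal basis $e_u\chi_\Gamma$. We call $(u,\Gamma)$ a \emph{state} with roots $u$. For a random matrix $Y$, let $\|Y\|_\ell$ be the larger of the norms of multiplication by $Y$ and by $Y^*$ on vectors of degree at most $\ell$. If the entries of $Y$ have degree at most $q$, then
\begin{equation}\label{eq:moment}
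 \E\|Y\|^{2p}\le\E\Tr(Y^*Y)^p=\sum_{u\in\cI}\big\|\underbrace{\cdots YY^*Y}_{p\text{ factors}}e_u\big\|^2\le|\cI|\,\|Y\|_{pq}^{2p}.
\end{equation}
Taking $p$ to be a multiple of $\log n$ gives the first of two facts that we use repeatedly. The second follows from hypercontractivity \cite[Chapter 9]{OD}.
\begin{enumerate}[(F1)]
\item If $Y$ has bounded degree and $\|Y\|_\ell\le C\ell^b$ for all $\ell$, then $\|Y\|=O((\log n)^b)$ w.v.h.p., and also in $L^p$ for $p=O(\log n)$.
\item If $\phi$ has bounded degree and $\|\phi\|=O(n^{-c})$, then $|\phi|\le n^{-c/2}$ w.v.h.p.
\end{enumerate}

A \emph{transition} for a shape $\beta$ is a triple $(\varphi,\Gamma,\Gamma')$, where $\varphi$ is a realization and $\Gamma\triangle\Gamma'=\varphi(E(\beta))$. Its row state is $(\varphi(U),\Gamma)$ and its column state is $(\varphi(V),\Gamma')$. The matrix of multiplication by $M_\beta$ counts transitions.

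The \emph{support} of $(u,\Gamma)$ consists of $Q$, the roots, and the vertices covered by $\Gamma$. Given a transition, let $A$ be the set of vertices of $\beta$ whose labels lie outside the column support, and $B$ the set of those whose labels lie outside the row support. Let $S$ be the remaining set. Every edge of $\varphi(E(\beta))$ belongs to $\Gamma$ or $\Gamma'$. Hence $A$ and $B$ are disjoint, and no edge meets both. Moreover $U\cap B=V\cap A=\emptyset$ and $\varphi^{-1}(Q)\subseteq S$. In particular, $S$ is a separator.

We call $\tau=(A,S,B)$ the \emph{cut} of the transition, and say that it is minimum if $S$ is. Let $T_\tau$ be $n^{-(|A|+|B|)/2}$ times the matrix that counts transitions with cut $\tau$. As operators on $\cH$,
\begin{equation}\label{eq:cuts}
 m_\beta=\sum_{\tau=(A,S,B)}n^{-(|S|-s(\beta))/2}\,T_\tau .
\end{equation}

In a transition with a minimum cut, call $K\in\cA(S)$ \emph{anchored} if $\varphi(N(K))\subseteq Q$. For $1\le D\le\ell$, let $\cH(Q,\ell,D)$ be the span of the states with at most $\ell$ edges in which every label outside $Q$ has degree at most $D$.

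\begin{lemma}\label{lem:cuts}
The following bounds hold, also when transitions carry bounded weights.
\begin{enumerate}[(a)]
\item Each $T_\tau$ has norm at most $C\ell^C$ on vectors of degree at most $\ell$.
\item For a minimum cut, the part of $T_\tau$ with exactly $j$ anchored components has norm at most $C\ell^{j/2}D^{(|\cA(S)|-j)/2}$ on $\cH(Q,\ell,D)$. Here $C$ does not depend on $Q$.
\end{enumerate}
In particular, $\|m_\beta\|_\ell\le C\ell^{a(\beta)/2}$.
\end{lemma}

\begin{proof}
We use the Schur test: the squared norm of a matrix is at most the product of its largest absolute row and column sums. The row states that occur have $O(\ell)$ edges, and in (b) they have degrees $O(D)$ outside $Q$. Fix a row state. There are at most $n^{|B|}$ choices for $\varphi|_B$. There are at most $C\ell^C$ choices for $\varphi|_{A\cup S}$, since it takes values in the support. Together with the symmetric count for columns, this proves (a).

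For (b), fix the set of anchored components. The row state determines $\varphi$ on $U$, and the pins are fixed. If $x\in A$, then the edges of $\Gamma$ at $\varphi(x)$ are exactly the images of the edges at $x$. Once $\varphi(x)$ is known, there are thus $O(1)$ choices for the labels of its neighbors. By Lemma \ref{lem:sep}(a), this leaves $O(1)$ choices on $S$ and on the components of $\beta-S$ that meet $U$.

The rest of $A$ is a union of active components. For each of them, choose the image of one edge that meets it and continue as before. This gives $O(\ell)$ choices. If the component is not anchored, we can start from an edge through a neighbor whose label is already known and lies outside $Q$, which gives $O(D)$ choices. The column count is symmetric, and each active component lies in exactly one of $A$ and $B$. This proves (b). The last claim follows from \eqref{eq:cuts} with $D=\ell$.
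\end{proof}

A \emph{spectator} of a shape or configuration is a component of its free vertices that contains no vertex of $U\cup V$, respectively no root. We apply this term to states by regarding $Q$ as the pins and the other labels of the support as free.

\begin{lemma}\label{lem:spect}
Consider a transition with a minimum cut. If the column state has no spectators, then every spectator of the row state is the image of an anchored component. If $a(\beta)=0$, then the two states have the same spectators, and $\varphi$ avoids them.
\end{lemma}

\begin{proof}
Call a free vertex of a state rooted if it is not in a spectator. By Lemma \ref{lem:sep}(a), each vertex of $\varphi(S)\setminus Q$ is a root of the row state or is joined to one through $\varphi(A)$. So it is rooted in the row state, and likewise in the column state. It follows that the vertices of $\varphi(A)$ outside the anchored components are rooted in the row state. The same holds for $\varphi(B)$ in the column state.

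Let $x$ be a rooted vertex of the column state outside the image of $\varphi$. A path of free vertices from $x$ to a root first meets the image of $\varphi$ in $\varphi(S)$, because the neighbors of $\varphi(B)$ lie in $\varphi(S\cup B)$. Up to that point the path is unchanged by the transition. Hence $x$ is rooted in the row state. This and the symmetric statement give both claims.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

Let $\cF_Q\subset\cF$ be spanned by the configurations in which no pin outside $Q$ is a root or lies in an edge. The union of these spaces is dense. Let $G_Q$ be the group of permutations of $[n]$ that fix $Q$ pointwise. A state determines a configuration $\gamma$ in $\cF_Q$ by forgetting the labels outside $Q$. The states that determine $\gamma$ form one $G_Q$-orbit, of size
\[
 (n-|Q|)(n-|Q|-1)\cdots(n-|Q|-|\gamma|+1)/\aut(\gamma).
\]
For $\psi\in\cF_Q$, let $J\psi\in\cH$ have coordinate $n^{-|\gamma|/2}\psi(\gamma)$ at each of these states. Say that $\psi$ has degree at most $\ell$ if it is supported on configurations with at most $\ell$ edges. Then $J$ maps such functions onto the $G_Q$-invariant vectors of degree at most $\ell$, and
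\begin{equation}\label{eq:iso}
 \|J\psi\|=(1-O(\ell^2/n))\|\psi\| .
\end{equation}

\begin{lemma}\label{lem:intertwine}
If $a(\beta)=0$, then each $\sT_S$ is bounded, its adjoint is the corresponding operator of the transposed shape, and both preserve $\cF_Q$. For $X,\sX$ as in Theorem \ref{thm:rate} and $\psi\in\CC^N\otimes\cF_Q$ of degree at most $\ell$,
\begin{equation}\label{eq:intertwine}
 \|XJ\psi-J\sX\psi\|\le C\ell^Cn^{-1/2}\|\psi\| .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sep}(a), the image of a free vertex of $S$ is a root or lies in an edge, both in $\gamma$ and in $\gamma_\iota$. So $\gamma$ is a configuration of $\cF_Q$ if and only if $\gamma_\iota$ is.

As there are no active components, a minimum separator $S$ belongs to just one cut $\tau$. Fix a row state with configuration $\gamma$. The transitions with this row state and cut $\tau$ correspond exactly to pairs consisting of an embedding $\iota$ and an injection of $B$ into the complement of the support. There are $(1-O(\ell/n))n^{|B|}$ such injections. The column configuration is $\gamma_\iota$, and $|\gamma_\iota|=|\gamma|-|A|+|B|$. The powers of $n$ cancel, and we obtain
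\[
 T_\tau J\psi=\Delta\,J\sT_S\psi,
\]
where $\Delta$ is diagonal with entries $1-O(\ell/n)$.

Let $n\to\infty$ with $\psi$ fixed. By \eqref{eq:iso} and Lemma \ref{lem:cuts}(b), we get $\|\sT_S\psi\|\le C\|\psi\|$ with $C$ independent of $Q$. The statement about adjoints is inherited from $T_\tau$ in the same way. By \eqref{eq:cuts} and Lemma \ref{lem:cuts}(a), we get \eqref{eq:intertwine} for $X=m_\beta$. The general case follows by replacing one factor at a time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $Q$ consist of the pins of the shapes and $k$ further labels. The matrices $X$ and $X^*$ preserve $G_Q$-invariance. By \eqref{eq:iso} and \eqref{eq:intertwine}, they have norm at most $\|\sX\|+C\ell^Cn^{-1/2}$ on invariant vectors of degree at most $\ell$. By symmetry, each summand in \eqref{eq:moment} equals one in which all entries of $u$ lie in $Q$, and then $e_u$ is invariant. Therefore
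\[
 \E\|X\|^{2p}\le N|\cI|\,\big(\|\sX\|+Cp^Cn^{-1/2}\big)^{2p}\qquad(p\le n^c).
\]
The tail bound follows from Markov's inequality, with $p$ a small power of $n$. The last statement follows from \eqref{eq:iso} and \eqref{eq:intertwine}, since $e_u=J\delta_u$ when $Q$ contains the entries of $u$.
\end{proof}

\subsection{Spectators and their extreme values}

For a mode $\mu$, write $Y_\mu=m_\mu$ and regard it as a scalar random variable. Lemma \ref{lem:cuts} gives $\|Y_\mu\|_\ell\le C\sqrt\ell$. Put $H_j^\mu(x)=\aut(\mu)^{j/2}\He_j(x/\sqrt{\aut(\mu)})$.

\begin{lemma}\label{lem:product}
Let $\beta_0$ be obtained from $\beta$ by deleting $j_\mu$ spectators of each mode $\mu$, together with the edges that meet them. Then
\[
 \Big\|m_\beta-\prod_\mu H_{j_\mu}^\mu(Y_\mu)\,m_{\beta_0}\Big\|_\ell\le C\ell^Cn^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\beta'$ be a shape whose pins include $\partial\mu$ and which has $j$ spectators of mode $\mu$. Let $\beta'_+$ and $\beta'_-$ have one more and one fewer. We claim that
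\begin{equation}\label{eq:recursion}
 \big\|Y_\mu m_{\beta'}-m_{\beta'_+}-j\aut(\mu)\,m_{\beta'_-}\big\|_\ell\le C\ell^Cn^{-1/2}.
\end{equation}
Here $j_\mu$ in the lemma is understood to be the total number of spectators of mode $\mu$, so that $\beta_0$ has none. The lemma then follows by induction, since $H^\mu_{j+1}(x)=xH^\mu_j(x)-j\aut(\mu)H^\mu_{j-1}(x)$.

Expand the product according to which free vertices of $\mu$ share labels with which vertices of $\beta'$. Let $I$ be the set of shared vertices. Each pattern gives a shape $\beta''$ in which doubled edges are deleted. Let $I_0\subseteq I$ be the set of free vertices outside $U\cup V$ that become isolated, and let $I_1=I\setminus I_0$. A vertex of $I_0$ lies in the same edges in $\beta'$ as in $\mu$, so its neighbors are pins or belong to $I$.

The pattern $I=\emptyset$ gives $m_{\beta'_+}$. If $I=I_0\ne\emptyset$, then by connectivity $\mu$ is identified with a spectator of $\beta'$. There are $j\aut(\mu)$ such patterns, and each gives $(1+O(1/n))m_{\beta'_-}$.

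Finally, suppose that $x\in I_1$, and let $S''$ be a minimum separator of $\beta''-I_0$. Summing out the labels of $I_0$ shows that this pattern contributes
\[
 O\big(n^{(s(\beta')-|S''|-|I_1|)/2}\big)\,m_{\beta''-I_0}.
\]
By Lemma \ref{lem:cuts}, it suffices to show that $S''\cup(I_1\setminus\{x\})$ is a separator of $\beta'$. Suppose a path from $U$ to $V$ in $\beta'$ avoids this set. It cannot meet $I_0$, since it would have to enter and leave through two different vertices of $I_1$. So it contains no pin and at most one vertex of $I$, and hence uses no deleted edge. It is then a path in $\beta''-I_0$ that avoids $S''$, a contradiction.
\end{proof}

Let $\cM_Q$ be the finite set of modes with $|\mu|\le k$ and $\emptyset\ne\partial\mu\subseteq Q$. Put $\zeta_\mu=Y_\mu/\sqrt{\log n}$, and let $\zeta^Q$ be the field that equals $\zeta$ on $\cM_Q$ and vanishes elsewhere.

\begin{lemma}\label{lem:field}
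\leavevmode
\begin{enumerate}[(a)]
\item For distinct modes, the variables $Y_\mu/\sqrt{\aut(\mu)}$ converge jointly, with all moments, to independent standard Gaussians.
\item Fix $b$. The maximum over $|Q|\le b$ of the distance from $\zeta^Q$ to the admissible fields supported on $\cM_Q$ tends to zero in probability.
\item Fix $Q$, an admissible field $z$ supported on $\cM_Q$, a number $0<\theta<1$, and signs $\varsigma_e$ for the edges on $Q$. With probability $1-o(1)$ there is an injection $\pi:Q\to[n]$ such that $\omega_{\pi(e)}=\varsigma_e$ for all these edges, and $\zeta_{\pi(\mu)}=\theta z_\mu+o(1)$ for all $\mu\in\cM_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\delta>0$ and a set $\Lambda\subset[n]$ of size $O(n^{1-\delta})$. Take a bounded number of distinct modes of bounded size, with pins in $\Lambda$. Let $Z_\mu$ be the sum of $\chi_\Gamma$ over the copies $\Gamma$ of $\mu$ whose free vertices avoid $\Lambda$, scaled to have variance one. The $Z_\mu$ are orthonormal, and they are independent of the signs on $\Lambda$. Counting copies shows that $Y_\mu-\sqrt{\aut(\mu)}Z_\mu$ has $L^2$ norm $O(n^{-\delta/2})$. By hypercontractivity and (F2), we may work with the vector $Z=(Z_\mu)$.

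\emph{Step 1: cumulants.} Let $W$ be a linear combination of the $Z_\mu$ with variance one. We claim that its cumulants satisfy
\begin{equation}\label{eq:cumulant}
 |\kappa_j(W)|\le(Cj)^{Cj}n^{-j/6}\qquad(j\ge3).
\end{equation}
Expand by multilinearity. The joint cumulant of $\chi_{\Gamma_1},\dots,\chi_{\Gamma_j}$ is at most $j^{2j}$ in absolute value. It vanishes unless every edge is covered an even number of times and the copies cannot be split into two nonempty edge-disjoint families. In a nonzero term, each free vertex $x$ thus lies in $d(x)\ge2$ copies.

Suppose that $d(x)=2$ for all free vertices of some $\Gamma_i$. The other copy through such an $x$ has the same edges at $x$. By connectivity it equals $\Gamma_i$, and this pair shares no edge with the remaining copies. That is impossible for $j\ge3$. So every copy has a free vertex with $d(x)\ge3$, and the number of distinct free vertices is
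\[
 \sum_{i}\ \sum_{x\text{ free in }\Gamma_i}\frac1{d(x)}\le\sum_i\Big(\frac{|\mu_i|}2-\frac16\Big),
\]
where $\mu_i$ is the mode of $\Gamma_i$. The coefficient of $\chi_{\Gamma_i}$ is $O(n^{-|\mu_i|/2})$, and there are at most $(Cj)^{Cj}$ patterns of overlap. This proves \eqref{eq:cumulant}, and hence (a).

\emph{Step 2: exponential moments.} Let $\mathcal G=\{\max_\mu|Z_\mu|\le\log n\}$. We claim that, uniformly for $|t|=O(\sqrt{\log n})$,
\begin{equation}\label{eq:mgf}
 \PP[\mathcal G^c]\le e^{-c\log^2n},\qquad \E\big[e^{t\cdot Z}1_{\mathcal G}\big]=(1+o(1))e^{|t|^2/2}.
\end{equation}
Let $R=\lceil\log^2n\rceil$ and $F(x)=\exp(\sum_{j\le2R}\kappa_j(W)x^j/j!)$. The Taylor coefficients of $F$ up to order $2R$ are $\E W^j/j!$. By \eqref{eq:cumulant}, $F(x)=\exp(x^2/2+o(1))$ for complex $|x|\le R$. Cauchy's estimate on $|x|=\sqrt j$ gives $|\E W^j|\le(Cj)^{j/2}$ for $j\le2R$. This implies the bound on $\PP[\mathcal G^c]$.

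Now write $t\cdot Z=|t|W$, and let $p_R$ be the Taylor polynomial of degree $R$ of the exponential. Cauchy's estimate on $|x|=2|t|$ gives $\E p_R(t\cdot Z)=F(|t|)+O(2^{-R}e^{2|t|^2})$. The moment bounds give $\E p_R(t\cdot Z)^2\le n^C$, so the contribution of $\mathcal G^c$ is $o(1)$. On $\mathcal G$ we have $|t\cdot Z|=o(R)$, so $p_R(t\cdot Z)=e^{t\cdot Z}+o(1)$. This proves \eqref{eq:mgf}.

\emph{Step 3: proof of (b).} Take $\Lambda=T$ and the modes in $\cM_T$. By \eqref{eq:mgf}, Markov's inequality and a finite net of directions, for every $\eps>0$ we have
\[
 \PP\big[|Z|^2>2(1+\eps)|T|\log n\big]=o(n^{-|T|}).
\]
By a union bound over $1\le|T|\le b$, with probability $1-o(1)$ all the fields $\zeta^Q/(1+\eps)$ are admissible.

\emph{Step 4: proof of (c).} Choose $\delta$ with $\theta^2=1-2\delta$. Take disjoint sets $\Lambda_x$ of size $\lfloor n^{1-\delta}\rfloor$ for $x\in Q$, and let $\Lambda$ be their union. For $\pi\in\prod_x\Lambda_x$, let $Z^\pi=(Z_{\pi(\mu)})_{\mu\in\cM_Q}$, and let $\mathcal E_\pi$ be the event that the signs on $\pi(Q)$ are as prescribed. Put $t_\mu=\theta z_\mu\sqrt{\log n/\aut(\mu)}$ and
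\[
 w_\pi=e^{t\cdot Z^\pi-|t|^2/2}\;1_{\{|Z^\pi-t|\le(\log n)^{1/4}\}}\;\frac{1_{\mathcal E_\pi}}{\PP[\mathcal E_\pi]} .
\]
Applying \eqref{eq:mgf} at $t\pm e_\mu$ shows that $Z^\pi-t$ has bounded exponential moments under the tilted measure on $\mathcal G$. Hence $\E w_\pi=1+o(1)$.

Suppose that $\pi$ and $\pi'$ agree exactly on $T$. Their common variables are those indexed by $\cM_T$. If $T=\emptyset$, then \eqref{eq:mgf} for the joint family gives $\E w_\pi w_{\pi'}\le1+o(1)$. Otherwise, on the support of $w_{\pi'}$, the factor of $w_{\pi'}$ that involves the common variables is at most
\[
 \exp\Big(\frac12\sum_{\mu\in\cM_T}t_\mu^2+o(\log n)\Big)\le n^{(1-2\delta)|T|+o(1)}
\]
by \eqref{eq:adm}. The product of the remaining factors of $w_\pi w_{\pi'}$ has expectation $O(1)$ by \eqref{eq:mgf}. Such pairs form a fraction $O(n^{-(1-\delta)|T|})$ of all pairs. Thus $\E(\sum_\pi w_\pi)^2\le(1+o(1))(\E\sum_\pi w_\pi)^2$, and with probability $1-o(1)$ some $w_\pi$ is nonzero.
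\end{proof}

\subsection{Localization at a set of labels}

For a reduced shape $\alpha$, define the random counterpart of \eqref{eq:modelz} by
\[
 m_{\alpha,Q}(z)=\sum_\cA\ \sum_{y:N(\cA)\hookrightarrow Q}\Bigg(\prod_{K\in\cA}z_{(K,y)}\Bigg)m_{\beta(\cA,y)} .
\]
Let $\cF_Q^\circ\subset\cF_Q$ be spanned by the configurations with no spectators and no edges consisting only of pins.

\begin{lemma}\label{lem:local}
Let $\alpha$ be reduced, and let $\mathcal R=\tm_\alpha-m_{\alpha,Q}(\zeta^Q)$.
\begin{enumerate}[(a)]
\item Fix $0<\delta\le1\le L$. On $\cH(Q,L\log n,\delta\log n)$, the norm of $\mathcal R$ is at most $CL^C\sqrt\delta+o(1)$, where $C$ depends only on $\alpha$.
\item For each fixed finitely supported $\psi\in\cF_Q^\circ$, w.v.h.p.\ we have
\[
 |\mathcal RJ\psi|=o(1),\qquad |J\psi|=\|\psi\|+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a=a(\alpha)$. If $a=0$ then $\mathcal R=0$, so assume $a\ge1$ when estimating $\mathcal R$. Let $f(\varphi)$ be the number of top families with $\varphi(N(\cA))\subseteq Q$. Let $m'$ be obtained from $m_\alpha$ by giving each realization the weight $f(\varphi)$. Then $m'$ is the sum, over $\cA$ and $y$, of the normalized graph matrices of $\alpha$ with $N(\cA)$ pinned by $y$. The spectators of these shapes are exactly the members of $\cA$. Lemma \ref{lem:product} and the bound $\|Y_\mu\|_\ell\le C\sqrt\ell$ give
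\begin{equation}\label{eq:wick}
 \big\|m'-(\log n)^{a/2}m_{\alpha,Q}(\zeta^Q)\big\|_\ell\le C\ell^{(a-1)/2}.
\end{equation}
After division by $(\log n)^{a/2}$, this error is $o(1)$ in (a), and also in (b) by (F1).

It remains to treat $m_\alpha-m'$. Consider a transition with a minimum cut. Since $\varphi^{-1}(Q)\subseteq S$, Lemma \ref{lem:sep}(b) shows that $f(\varphi)=1$ if there are $a$ anchored components, and $f(\varphi)=0$ otherwise. Hence
\[
 m_\alpha-m'=T'+T''.
\]
Here $T'$ collects the transitions with a minimum cut and at most $a-1$ anchored components. The operator $T''$ collects the other cuts with bounded weights, and has norm at most $C\ell^Cn^{-1/2}$ in degree $\ell$. By Lemma \ref{lem:cuts}(b), the norm of $T'$ on $\cH(Q,\ell,D)$ is at most $C\ell^{(a-1)/2}\sqrt D$, with $C$ independent of $Q$. This proves (a).

In (b), the vector $T''J\psi$ is negligible by (F2). The vector $T'J\psi$ is $G_Q$-invariant and has bounded degree and norm. By Lemma \ref{lem:spect}, it is supported on states with at most $a-1$ spectators. It is thus a bounded linear combination of finitely many vectors $J1_\gamma$, where $\gamma$ has at most $a-1$ spectators. Regard $\gamma$ as a shape with pins $Q$, with $U$ its root tuple and $V=\emptyset$. Then $J1_\gamma$ is the single column of $m_\gamma/\aut(\gamma)$. The only minimum separator is $Q$, and its active components are the spectators. By Lemma \ref{lem:cuts} and (F1), $|T'J\psi|=O((\log n)^{(a-1)/2})$ w.v.h.p. This proves the first claim of (b).

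For the second, by \eqref{eq:iso} and (F2) it suffices to show that $|J\psi|^2$ has variance $O(1/n)$. Expand it as a sum over pairs of labeled copies of configurations $\gamma,\gamma'$ with the same roots, and group the terms by their overlap. Suppose that $w$ free vertices are shared, and that $i$ of these are isolated in the symmetric difference. The unshared free vertices are not roots, so they are not isolated. The group therefore has $L^2$ norm at most
\[
 Cn^{-(|\gamma|+|\gamma'|)/2}\cdot n^i\cdot n^{(|\gamma|+|\gamma'|-w-i)/2}=Cn^{-(w-i)/2}.
\]
If $i=w$, then the free neighbors of shared vertices are shared. As there are no spectators, all free vertices are shared. As every edge contains a free vertex, the two copies coincide and the group is constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: lower bound}

Write
\begin{gather*}
 X=P(\tm_{\alpha_1},\dots,\tm_{\alpha_r}),\qquad X_Q(z)=P(m_{\alpha_1,Q}(z),\dots,m_{\alpha_r,Q}(z)),\\
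 \sX(z)=P(\sm_{\alpha_1}(z),\dots,\sm_{\alpha_r}(z)),\qquad c_*=\sup_{z\ \mathrm{admissible}}\|\sX(z)\| .
\end{gather*}
By Lemma \ref{lem:cuts} and (F1), $\|X\|$ is bounded in every $L^p$.

Split a configuration of $\cF_Q$ into its edges on $Q$, its spectators, and the rest. This identifies $\cF_Q$ with a tensor product of three spaces, the last of which is $\cF_Q^\circ$. Let $a(\beta)=0$. By Lemma \ref{lem:spect}, $\sm_\beta$ acts trivially on the spectators. Edges on $Q$ play no role in the definition of an embedding, and are only toggled. A Fourier transform in these edges turns toggles into signs. Thus, on $\cF_Q$, the operator $\sm_\beta$ is a direct sum of copies of operators $\sm_\beta^\varsigma$ on $\cF_Q^\circ$, indexed by the sign patterns $\varsigma$ on $Q$. The decomposition is the same for all $\beta$, and we use the superscript $\varsigma$ also for polynomials in these operators. For finitely supported $\psi\in\cF_Q^\circ$, the definition of $J$ gives
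\begin{equation}\label{eq:signs}
 (J\sm_\beta\psi)(\omega)=(J\sm_\beta^\varsigma\psi)(\omega)\qquad\text{whenever }\omega|_Q=\varsigma .
\end{equation}

Fix $\eps>0$, and let $z$ be $\theta$ times an admissible field, with $0<\theta<1$. Coordinates with $|\mu|>k$ do not affect $\sX(z)$, so we set them to zero. Choose $Q$ so large that $z$ is supported on $\cM_Q$ and the norm of $\sX(z)$ on $\CC^N\otimes\cF_Q$ exceeds $\|\sX(z)\|-\eps$. There are then a sign pattern $\varsigma$ and a finitely supported unit vector $\psi\in\CC^N\otimes\cF_Q^\circ$ with
\[
 \|\sX^\varsigma(z)\psi\|>\|\sX(z)\|-\eps .
\]

Let $\alpha$ be one of the $\alpha_i$ or its transpose, and let $\psi'\in\cF_Q^\circ$ be finitely supported. By (F1), the quantities $|\zeta^Q|$, $\|\tm_\alpha\|$ and $\|m_{\beta(\cA,y)}\|$ are bounded w.v.h.p. Combining Lemma \ref{lem:local}(b), \eqref{eq:intertwine}, (F2) and \eqref{eq:signs}, we find that w.v.h.p.
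\[
 1_{\{\omega|_Q=\varsigma\}}\,\big|\tm_\alpha J\psi'-J\sm_\alpha^\varsigma(z)\psi'\big|\le C|\zeta^Q-z|+o(1).
\]
Apply this to the finitely many vectors that arise when the monomials of $\sX^\varsigma(z)$ act on $\psi$ one factor at a time. Using the second claim of Lemma \ref{lem:local}(b), we conclude that w.v.h.p.
\[
 \omega|_Q=\varsigma\quad\Longrightarrow\quad\|X\|\ge\|\sX(z)\|-\eps-C|\zeta^Q-z|-o(1).
\]
Permuting the labels preserves both the law of $\omega$ and the value of $\|X\|$. By a union bound, the implication holds simultaneously for all of the at most $n^{|Q|}$ placements of $Q$ in $[n]$. Lemma \ref{lem:field}(c) supplies a placement with the right signs and field. Hence $\|X\|\ge\|\sX(z)\|-2\eps$ with probability $1-o(1)$.

Let $\theta\to1$, and take the supremum over fields. We obtain $c_*\le\liminf\E\|X\|<\infty$ and
\begin{equation}\label{eq:lower}
 \PP\big[\|X\|\ge c_*-\eps\big]\to1\qquad\text{for every }\eps>0 .
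\end{equation}

\subsection{Proof of Theorem \ref{thm:main}: upper bound}

We will show that $\limsup\E\|X\|\le c_*$. Together with \eqref{eq:lower} this gives convergence in $L^1$, and then in every $L^p$ because all moments are bounded. Replacing $P$ by its self-adjoint dilation, we may assume that $X$ and $X_Q(z)$ are self-adjoint and that $\|X\|$ is the largest eigenvalue of $X$. Fix $0<\eps<1$. In this subsection, $C$ depends only on $P$, $k$ and the shapes.

\emph{Step 1: the localized matrices.} For fixed $b$, let $\Xi=\max_{|Q|\le b}\|X_Q(\zeta^Q)\|$. We claim that
\begin{equation}\label{eq:Xi}
 \limsup_{n\to\infty}\E\,\Xi^2\le c_*^2 .
\end{equation}
For deterministic $z$ supported on $\cM_Q$, Theorem \ref{thm:rate} gives $\|X_Q(z)\|\le\|\sX(z)\|+o(1)$ w.v.h.p. The matrices $m_{\beta(\cA,y)}$ are bounded w.v.h.p., so a finite net makes this uniform over bounded sets of fields. By symmetry and a union bound, it is also uniform in $Q$. Lemma \ref{lem:field}(b) now gives $\Xi\le c_*+o(1)$ in probability. Moreover, each $\|X_Q(\zeta^Q)\|$ is bounded in $L^{\log n}$ by (F1) and H\"older's inequality. There are $O(n^b)$ sets $Q$, so $\E\,\Xi^4$ is bounded in $n$. This proves \eqref{eq:Xi}.

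\emph{Step 2: a test vector of low degree.} Write $X=\sum_{j\le q}X_j$, where $X_j$ is homogeneous of degree $j$ in the signs. For $\eta\in[0,1]$, the matrix $X^{(\eta)}=\sum_j(1-\eta)^jX_j$ is obtained by averaging $X$ after resampling each sign with probability $\eta$. So $\E\|X^{(\eta)}\|\le\E\|X\|$. Interpolation at $q+1$ values of $\eta$ gives
\begin{equation}\label{eq:parts}
 \E\|X_j\|\le C,\qquad \E\|X-X^{(\eta)}\|\le C\eta .
\end{equation}

Let $t=\eps^{-1}\log(N|\cI|)$, $\rho=e^{tX}/\Tr e^{tX}$ and $\Phi=\rho^{1/2}$. We view $\Phi$ as a random vector on which matrices act column by column, so that all earlier operator bounds apply. Then $|\Phi|=1$ for every $\omega$. The entropy of $\rho$ is at most $\log(N|\cI|)$, so
\begin{equation}\label{eq:gibbs}
 \langle\Phi,X\Phi\rangle=\E\Tr\rho X\ge\E\|X\|-\eps .
\end{equation}

Let a superscript $e$ indicate that $\omega_e$ has been flipped. For $x,x'>0$, the Cauchy--Schwarz inequality gives $4(\sqrt x-\sqrt{x'})^2\le(x-x')(\log x-\log x')$. Apply this to pairs of eigenvalues of $\rho$ and $\rho^e$, and sum against the squared overlaps of the eigenvectors. We obtain
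\[
 4|\Phi-\Phi^e|^2\le\Tr(\rho-\rho^e)(\log\rho-\log\rho^e)=t\Tr(\rho-\rho^e)(X-X^e).
\]
The right side has expectation $2t\,\E\Tr\rho(X-X^e)$, and $\sum_e(X-X^e)=2\sum_jjX_j$. Write $\Phi=\sum_\Gamma\widehat\Phi(\Gamma)\chi_\Gamma$. By \eqref{eq:parts},
\begin{equation}\label{eq:energy}
 \sum_\Gamma|\Gamma|\,|\widehat\Phi(\Gamma)|^2=\frac14\sum_e\E|\Phi-\Phi^e|^2\le C\eps^{-1}\log n .
\end{equation}

\emph{Step 3: revealing the labels of high degree.} Let $\mathcal S$ contain each edge on $[n]$ independently with probability $\eta=\lambda/\log n$, where the constant $\lambda$ is chosen below. For $\Gamma_0\subseteq\mathcal S$, let $Q$ be the set of vertices covered by $\Gamma_0$, and let
\[
 \phi=\phi_{\mathcal S,\Gamma_0}=\sum_{\Gamma:\,\Gamma\cap\mathcal S=\Gamma_0}\widehat\Phi(\Gamma)\chi_\Gamma .
\]
Write $\mathbf E=\E_{\mathcal S}\sum_{\Gamma_0\subseteq\mathcal S}$. We have the two identities
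\begin{equation}\label{eq:two}
 \mathbf E\langle\phi,X\phi\rangle=\langle\Phi,X^{(\eta)}\Phi\rangle,\qquad \mathbf E\,|\phi(\omega)|^2=1\quad\text{for every }\omega .
\end{equation}
The first holds because $\Gamma\cap\mathcal S=\Gamma'\cap\mathcal S$ with probability $(1-\eta)^{|\Gamma\triangle\Gamma'|}$. The second follows from $|\Phi|=1$ by Parseval's identity in the signs indexed by $\mathcal S$.

Call $\Gamma$ \emph{good} for $\mathcal S$ if, with $\Gamma_0=\Gamma\cap\mathcal S$,
\[
 |\Gamma|\le L\log n,\qquad \deg_\Gamma(x)\le\delta\log n\ \text{ for all }x\notin Q,\qquad |Q|\le b .
\]
Draw $\Gamma$ with probability $|\widehat\Phi(\Gamma)|^2$, independently of $\mathcal S$. We choose the constants in the order $L,\delta,\lambda,b$.

By \eqref{eq:energy}, the first condition fails with probability at most $\eps^2$ if $L=C\eps^{-3}$. Next, replace the factors of $X$ by those of $X_Q(\zeta^Q)$ one at a time. Each factor raises the number of edges and the vertex degrees by a bounded amount. Lemmas \ref{lem:cuts} and \ref{lem:local}(a) therefore show that $X-X_Q(\zeta^Q)$ has norm at most $CL^C\sqrt\delta+o(1)$ on $\cH(Q,L\log n,\delta\log n)$. Only the $o(1)$ term depends on $b$. We choose $\delta$ so that $CL^C\sqrt\delta\le\eps$.

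A graph with at most $L\log n$ edges has at most $CL/\delta$ vertices of degree above $\delta\log n$. Each of them is missing from $Q$ with probability at most $e^{-\lambda\delta}$. We choose $\lambda$ so that $(CL/\delta)e^{-\lambda\delta}\le\eps^2$. Finally, the mean of $|Q|$ is at most $C\lambda/\eps$ by \eqref{eq:energy}, and we take $b=C\lambda\eps^{-3}$. With these choices, $\Gamma$ is good with probability at least $1-3\eps^2$. If $\phi=\phi_g+\phi_b$ is the decomposition into good and remaining Fourier terms, this says that
\begin{equation}\label{eq:bad}
 \mathbf E\|\phi_b\|^2\le3\eps^2 .
\end{equation}

\emph{Step 4: conclusion.} Let $X'=X_Q(\zeta^Q)$ if $|Q|\le b$, and $X'=0$ otherwise. In the latter case $\phi_g=0$. Since $X-X'$ is self-adjoint,
\[
 \langle\phi,X\phi\rangle=\langle\phi,X'\phi\rangle+\langle\phi,(X-X')\phi_g\rangle+\langle(X-X')\phi,\phi_b\rangle .
\]
Apply $\mathbf E$ to this identity. As $\|X'\|\le\Xi$ for every $\omega$, the second identity in \eqref{eq:two} bounds the first term by $\E\,\Xi$. The second term is at most $\eps+o(1)$ in absolute value, by the choice of $\delta$. By the Cauchy--Schwarz inequality, \eqref{eq:two} and \eqref{eq:bad}, the third is at most
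\[
 \sqrt3\,\eps\,\big(\E(\|X\|+\Xi)^2\big)^{1/2}.
\]
The bound in \eqref{eq:Xi} does not depend on $b$, and $\eta\to0$. Combining \eqref{eq:parts}, \eqref{eq:gibbs} and \eqref{eq:two}, we obtain $\limsup\E\|X\|\le c_*+C\eps$. As $\eps$ was arbitrary, Theorem \ref{thm:main} is proved. \qed

\subsection{Proof of Corollary \ref{cor:norm}}

Summing over the labels of the $h$ isolated vertices multiplies the graph matrix by $(1+O(1/n))n^h$, so we may assume that $h=0$. The components outside $\alpha_0$ are then the spectators of $\alpha$. By Lemma \ref{lem:product} and \eqref{eq:moment},
\[
 \E\Big\|m_\alpha-\prod_\mu H^\mu_{j_\mu}(Y_\mu)\,m_{\alpha_0}\Big\|\to0 .
\]
By Theorem \ref{thm:main}, $\|\tm_{\alpha_0}\|$ converges in $L^2$ to $\sup_z\|\sm_{\alpha_0}(z)\|$. By Lemma \ref{lem:field}(a), the scalar factor is bounded in $L^2$, and its mean absolute value converges to the stated Gaussian product. This proves the formula.

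It remains to see that the limit is positive. Fix $\cA$ and $y$. The field that equals a small positive constant on the modes $(K,y)$, $K\in\cA$, and vanishes elsewhere is admissible. For this field all terms of \eqref{eq:modelz} have nonnegative matrix entries. The term $\sm_{\beta(\cA,y)}$ is nonzero: for any minimum separator $S$, an embedding exists in the configuration formed by $A\cup S$ and the edges that meet $A$, rooted at $U$ and with all of $S$ pinned. \qed

\end{document}
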